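\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Ent}{\mathsf{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ez}{\epsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cl}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Restricted Projections to Hyperplanes]{Sharp Exceptional Set Estimates for Restricted Projections to Hyperplanes in $\R^{n+1}$}
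\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma\subset S^n$ be a $C^2$ hypersurface with at least $r\ge1$ non-zero principal curvatures, and let $\pi_z$ be the orthogonal projection to $z^\perp$. For analytic $Z\subset\R^{n+1}$ and $0<\sigma\le\min\{\dim Z,n\}$ we prove
\[
\dim\{z\in\Sigma:\dim\pi_z(Z)<\sigma\}\le\max\{\sigma-1,\ n-1-r/2\}.
\]
Thus the Kaufman--Mattila bound improves by a full unit on $\Sigma$, down to codimension $r/2$. We also obtain the sharp dependence on $\dim Z$ down to a codimension larger than $r/2-1$. In particular, if $r\ge2$ and $\sigma>n-1$, the optimal bound is $\max\{2\sigma-\dim Z-1,n-2\}$. There are dual estimates for projections to lines.

The proof converts the entropies of a measure with respect to planks into a transport system with three velocities. The Ren--Wang theorem gives pointwise constraints on this system, and the main step is a flux inequality for all systems obeying these constraints.
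\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $z\in S^n$, let $\pi_z:\R^{n+1}\to z^\perp$ be the orthogonal projection. When all directions are allowed, the size of the set of bad directions is completely understood.

\begin{thm}\label{classical}
Let $Z\subset\R^{n+1}$ be analytic and $0<\sigma\le\min\{\Hd Z,n\}$. Then
\[
\Hd\{z\in S^n:\Hd\pi_z(Z)<\sigma\}\le\max\{2\sigma-\Hd Z,\ \lceil\sigma\rceil-1\}\le\sigma .
\]
\end{thm}

The bound $\sigma$ refines Marstrand's theorem \cite{Mar} and is due to Kaufman \cite{Ka} and Mattila \cite{Mat}. The sharp bound was proved in the plane by Ren--Wang \cite{RW}, building on Orponen--Shmerkin \cite{OS}. It was extended to all $n$ by Cholak et al.\ \cite{CCLLMS}.

The restricted projection problem, promoted by F\"assler--Orponen \cite{FO}, asks what happens when $z$ is confined to a curved submanifold $\Sigma\subset S^n$. In $\R^3$, Gan--Guo--Guth--Harris--Maldague--Wang \cite{GGGHMW} showed the following.

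\begin{thm}\label{planes}
Let $\Sigma\subset S^2$ be a $C^2$ curve with non-vanishing geodesic curvature, let $Z\subset\R^3$ be Borel, and let $0<\sigma<2$. Then
\[
\Hd\{z\in\Sigma:\Hd\pi_z(Z)<\sigma\}\le\max\{1+\sigma-\Hd Z,\,0\}.
\]
\end{thm}

Projections to lines in $\R^3$ were treated by K\"aenm\"aki--Orponen--Venieri \cite{KOV} and Pramanik--Yang--Zahl \cite{PYZ}. See Xie \cite{Xie} for recent progress on the associated Furstenberg problem. Gan--Guo--Wang \cite{GGW} obtained almost everywhere theorems for smooth non-degenerate curves in all dimensions.

Our starting point is the work of Liu \cite{Liu} on $C^2$ hypersurfaces $\Sigma\subset S^n$, $n\ge3$, whose principal curvatures are non-zero and of one sign. Liu proved that $\{z\in\Sigma:\Hd(Z\cdot z)<\sigma\}$ has dimension at most $n-2+\sigma$ when $\sigma<\min\{\Hd Z,1\}$. Projections to hyperplanes for the same class of $\Sigma$ are studied in \cite{Liu2}. The recent theorem of Cohen--Shmerkin--Wang--Zakharov \cite{CSWZ} on spread-out families does not apply here, since a hypersurface is close to a great sphere at every small scale.

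We show that on a curved hypersurface both bounds in Theorem \ref{classical} drop by one. Put
\[
c_1=\tfrac12,\qquad c_2=c_3=1,\qquad c_r=\frac{r^2}{2r+4}\quad(r\ge4),
\]
so that $r/2-1<c_r\le r/2$.

\begin{thm}\label{main}
Let $n\ge2$, and let $\Sigma\subset S^n$ be an $(n-1)$-dimensional $C^2$ manifold with at least $r\ge1$ non-zero principal curvatures at every point. Let $Z\subset\R^{n+1}$ be analytic, let $0<\sigma\le\min\{\Hd Z,n\}$, and put $E_\sigma=\{z\in\Sigma:\Hd\pi_z(Z)<\sigma\}$. Then
\begin{align}
\Hd E_\sigma&\le\max\{\sigma-1,\ n-1-r/2\},\label{main1}\\
\Hd E_\sigma&\le\max\{2\sigma-\Hd Z-1,\ \lceil\sigma\rceil-2,\ n-1-c_r\}.\label{main2}
\end{align}
In particular, $\Hd\pi_z(Z)=\min\{\Hd Z,n\}$ for almost every $z\in\Sigma$.
\end{thm}

Nothing is assumed about the signs of the curvatures. The next example shows that each estimate is sharp, for every $\Sigma$, unless its last term is strictly the largest. For \eqref{main2} this never happens when $r\ge2$ and $\sigma>n-1$.

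\begin{ex}
Let $1<\sigma\le\min\{a,n\}$, $a<\sigma+1$ and $q=\lceil\sigma\rceil-2$. Fix $z_0\in\Sigma$. Let $W$ be spanned by $q$ independent tangent vectors and the normal of $\Sigma\subset S^n$ at $z_0$. Let $\Pi$ be spanned by $z_0$ and a further independent tangent vector. Near $z_0$, the set $\Sigma\cap(W\oplus\Pi)$ is a manifold of dimension $q+1$, and reduction modulo $W$ maps it submersively to the directions of $\Pi$.

Take $Z=W+Z'$, where $Z'\subset\Pi$ has dimension $a-q-1$. Then $E_\sigma$ contains the preimage of the set of directions along which $Z'$ projects to dimension less than $\sigma-q-1$. By the examples of Kaufman--Mattila \cite{KM}, or by a product example, this set can be made non-empty, of dimension arbitrarily close to $(2\sigma-a-q-1)_+$, and located in a given arc. So $\Hd E_\sigma$ can be arbitrarily close to $\max\{2\sigma-a-1,q\}$. This equals $\sigma-1$ when $a=\sigma$.
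\end{ex}

\begin{remark}
The threshold in \eqref{main1} has an arithmetic meaning. Let $\Sigma$ be a small sphere, so that $r=n-1$. After a linear map, its cone is $\{(y,t):|y|=|t|\}$. This cone contains $\gtrsim R^{n-1}$ primitive integer vectors of length at most $R$, with directions $\gtrsim1/R$ apart. For $Q\ge R$, the projection along any of them maps $Q^{-1}\mathbb Z^{n+1}\cap B(0,1)$ to $\lesssim RQ^n$ points. Take $Q=\delta^{-a/(n+1)}$ and $R=\delta^{-\tau/(n-1)}$. At scale $\delta$, an $a$-dimensional set then loses dimension in a $\tau$-dimensional set of directions whenever $\tau<a\frac{n-1}{n+1}$. This allows $\tau>a-1$ precisely when $a-1<\frac{n-1}2$.

We do not determine the optimal bound below this threshold. For $r\ge3$ we also do not know whether $c_r$ can be replaced by $r/2$ in \eqref{main2}.
\end{remark}

The proof has a symmetry exchanging hyperplanes and lines. It gives the following, which for $j=0$ and $r\ge2$ strengthens the theorem of \cite{Liu}.

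\begin{thm}\label{lines}
Let $\Sigma$ and $Z$ be as in Theorem \ref{main}. Let $0<\sigma\le1$, let $j\ge0$ be an integer with $j+\sigma\le\Hd Z$, and put $E'_\sigma=\{z\in\Sigma:\Hd(Z\cdot z)<\sigma\}$. Then
\begin{align}
\Hd E'_\sigma&\le\max\{n-1+\sigma-\Hd Z,\ n-1-r/2\},\label{lines1}\\
\Hd E'_\sigma&\le\max\{n-2-j+(2\sigma+j-\Hd Z)_+,\ n-1-c_r\}.\label{lines2}
\end{align}
\end{thm}

\subsection{Restricted projections and transport systems}
A point of $\Sigma$ determines a line and a hyperplane containing it, and hence planks with sides $\delta^u$, $\delta^{u-x}$ (repeated $n-1$ times) and $\delta^{u-2x}$. These planks are essentially unchanged when the point moves by $\delta^x$. Let $G(x,u)$ be the normalized entropy of a measure on $Z$ with respect to them. We regard $x$ as time and $u$ as position. The entropy then behaves like a gas with velocities $0$, $1$ and $2$, whose particles can only slow down.

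\begin{definition}[Transport system]\label{system}
Let $\kappa:[0,\infty)\to[0,\infty)$ be bounded and measurable. An \emph{$(r,\kappa)$-system} consists of a Lipschitz function $G$ and bounded measurable functions $d_0,d_1,d_2\ge0$ on $[0,\infty)\times\R$, with $d_0,d_2\le1$, such that:
\begin{enumerate}
\item[(S1)] $\partial_uG=d_0+d_1+d_2$ and $\partial_xG=-d_1-2d_2$ almost everywhere.
\item[(S2)] $d_0(x,u)$ is non-decreasing in $x$, and $d_2(x,v+2x)$ is non-increasing in $x$.
\item[(S3)] At almost every $(x,u)$, with $\kappa=\kappa(x)$,
\begin{align*}
d_0<1&\implies d_1\le\kappa-\min\{\{\kappa\},1-d_0\},\\
d_2>0&\implies d_1\ge r-\kappa+\min\{\{\kappa\},d_2\}.
\end{align*}
\end{enumerate}
We write $K(x)=\int_0^x\kappa$ and $\varphi(u)=\lim_{x\to\infty}d_0(x,u)$. We denote by $\cK$ the support of the measure $(1-\varphi)\,du$.
\end{definition}

In the application, $\kappa(x)$ is the codimension of the exceptional set at scale $\delta^x$. The heart of the paper is the following bound for the mass crossing a point of $\cK$.

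\begin{thm}\label{flux}
Consider an $(r,\kappa)$-system with $K(x)\le\kappa_0x$ for all $x$, where $\kappa_0<r/2$. Then
\[
G(0,u)-G(x,u)\le K(x),\qquad u\in\cK,\ x\ge0 .
\]
\end{thm}

The projection theorems follow from its consequence below.

\begin{prop}\label{mass}
In the setting of Theorem \ref{flux}, let $L\in\R$ and $0\le\varphi_*<1$ satisfy $\int_{L-y}^L\varphi\le\varphi_*y$ for all $y>0$. Then
\begin{equation}\label{masseq}
G(0,L)-G(0,L-y)\le\int_{L-y}^L\varphi+By,\qquad y>0,
\end{equation}
with $B=\kappa_0$. If $\kappa_0<c_r$, this holds with $B=\lfloor\kappa_0\rfloor+(\varphi_*+\{\kappa_0\}-1)_+$.
\end{prop}

The only deep result we use is the planar theorem of Ren--Wang. Our entropy function is inspired by the local entropy averages of Hochman--Shmerkin \cite{HS} and the branching functions of \cite{OS,CPZ}. Conditions (S1)--(S2) resemble the kinetic formulation of conservation laws \cite{LPT}. The last part of Section \ref{s:mass} is a weighted form of the density theorems for sumsets of Mann \cite{Mann} and Macbeath \cite{Mac}.

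\subsection{Sketch of the proof of Theorem \ref{flux}}
Call a point with $d_0<1$ a \emph{hole}, and a point with $d_2>0$ a \emph{fast particle}. By (S3), the flux of velocity $1$ through a hole is at most $\kappa$. The difficulty is that fast particles can cross a hole when $\kappa\ge r/2$.

At such a crossing we measure two quantities. The first, $e$, is the excess of the flux through the hole. The second, $f$, is the deficiency of the mass overtaken by the particle. If the hole survives for as long again, the overtaken mass must either stop or pass through it, and this forces $f>0$. It remains to prove that $e$ and $f$ cannot both be positive. For this we go back in time from one crossing to another. Following the hole trades $e$ for $f$, and following the particle trades $f$ for $e$. For even $r$ these trades lose nothing. For odd $r$ they lose a factor of two, and we need a third move, with velocity $1$.

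\medskip\noindent\textbf{Organization.}
Section \ref{s:prelim} collects facts on entropy, and Section \ref{s:system} constructs the transport system. Theorem \ref{flux} and Proposition \ref{mass} are proved in Sections \ref{s:flux} and \ref{s:mass}. Section \ref{s:proof} deduces Theorems \ref{main} and \ref{lines}.

\medskip\noindent\textbf{Notation.}
We write $m=n-1$, $\{t\}=t-\lfloor t\rfloor$, $t_+=\max\{t,0\}$, $t_-=(-t)_+$ and $\cl{t}=\min\{t_+,1\}$. Implicit constants in $\lesssim$ do not depend on $\delta$.

\section{Preliminaries}\label{s:prelim}

Consider a sequence of scales $\delta=2^{-N}\to0$, probability measures $\mathbb P=\mathbb P_N$, and events $\Omega=\Omega_N$ with $\mathbb P(\Omega)=\delta^{o(1)}$. A \emph{partition} means a sequence of partitions with $\delta^{-O(1)}$ atoms. For a bounded random vector $Y$, let $[Y]_w$ be the partition according to the dyadic cube of side $2^{-\lfloor Nw\rfloor}$ containing $Y$.

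\begin{lemma}\label{unif}
Given countably many partitions $\cQ$, we can pass to a subsequence and shrink $\Omega$, keeping $\mathbb P(\Omega)=\delta^{o(1)}$, so that the following holds. For each $\cQ$ there is a number $\Ent(\cQ)$ such that $\mathbb P(Q)$ and $\mathbb P(Q\cap\Omega)$ both equal $\delta^{\Ent(\cQ)+o(1)}$, uniformly over the atoms $Q$ meeting $\Omega$.
\end{lemma}

\begin{proof}
First take $k$ partitions. Discard the atoms of mass below a large power of $\delta$. By dyadic pigeonholing, arrange that in each partition the atoms meeting $\Omega$ have comparable masses. Let $p_*$ be the remaining mass. Repeatedly remove any atom in which the remaining set is non-empty and has relative measure less than $p_*/(2k)$. This removes mass at most $p_*/2$. Finally, let $k\to\infty$ slowly and take a diagonal subsequence.
\end{proof}

We apply this lemma tacitly to all partitions that occur, and to their joins, with rational parameters. Further applications do not change the values already defined. The number $\Ent(\cQ)$ is the limit of the Shannon entropy of $\cQ$ under $\mathbb P(\cdot\mid\Omega)$, divided by $\log(1/\delta)$. So $\Ent$ and $\Ent(\cQ\mid\cF)=\Ent(\cQ,\cF)-\Ent(\cF)$ obey the usual entropy inequalities. Two partitions are \emph{equivalent} if each atom of either meets $O(1)$ atoms of the other. Equivalent partitions are interchangeable in $\Ent$.

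\begin{thm}[Ren--Wang]\label{RW}
Given $s\in(0,1]$, $t\in(0,2]$ and $\ez'>0$, there is $\ez>0$ with the following property. Let $X,Y,S$ be bounded real random variables, $\cF$ a partition, and $\eta>0$. Suppose that for $0\le w\le\eta$,
\[
\Ent([X,Y]_w\mid\cF)\ge tw-\ez\eta,\qquad\Ent([S]_w\mid[X,Y]_\eta,\cF)\ge sw-\ez\eta .
\]
Then
\[
\Ent([S,X+SY]_\eta\mid\cF)\ge\Ent([S]_\eta\mid[X,Y]_\eta,\cF)+\big(\min\{t,\tfrac{s+t}2,1\}-\ez'\big)\eta .
\]
\end{thm}

This is \cite[Theorem 4.1]{RW} after point-line duality, applied at scale $\Delta=\delta^\eta$ inside one atom of $\cF$. That theorem concerns a $(\Delta,t,\Delta^{-\ez})$-set of lines, each carrying a $(\Delta,s,\Delta^{-\ez})$-set of about $M$ squares. It states that the union has $\gtrsim M\Delta^{-\min\{t,(s+t)/2,1\}+\ez'}$ squares. Lemma \ref{unif} turns our entropy hypotheses into these non-concentration conditions.

We also need a standard form of Marstrand's slicing theorem. We write $Y_{\le i}=(Y_1,\dots,Y_i)$ and $Y_{>i}=(Y_{i+1},\dots,Y_m)$.

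\begin{lemma}\label{slice}
Let $Y\in\R^m$ be bounded, with $\Ent([Y]_w\mid\cF)\ge\alpha w-\ez\eta$ for $0\le w\le\eta$. Then in a suitable orthonormal basis, for all $0\le i<m$ and $0\le w\le\eta$,
\[
\Ent([Y_{\le i}]_\eta\mid\cF)\ge\min\{\alpha,i\}\eta-\ez\eta,\qquad
\Ent([Y_{i+1}]_w\mid[Y_{\le i}]_\eta,\cF)\ge\cl{\alpha-i}w-\ez\eta .
\]
One basis serves for finitely many vectors and all orderings of the coordinates.
\end{lemma}

\begin{proof}
Take two conditionally independent samples in an atom of $\cF$. For $0\le y\le\eta$, they are within distance $\delta^y$ with probability at most $\delta^{\alpha y-\ez\eta-o(1)}$. In a random basis, two points at distance about $\delta^y$ share an atom of $([Y_{\le i}]_\eta,[Y_{i+1}]_w)$ with probability $\lesssim\delta^{i(\eta-y)+(w-y)_+}$. Moreover,
\[
\alpha y+i(\eta-y)+(w-y)_+\ge\min\{\alpha,i\}\eta+\cl{\alpha-i}w .
\]
Sum over dyadic distances and use Markov's inequality to fix a basis for each $\delta$. The joint entropy is then at least the right side minus $\ez\eta$. Taking $w=0$ gives the first claim. The second is trivial if $\alpha\le i$, and otherwise follows from $\Ent([Y_{\le i}]_\eta)\le i\eta$.
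\end{proof}

\section{The transport system of a family of projections}\label{s:system}

Let $\nu,\xi:[0,1]^m\to S^n$ be $C^1$ maps with $\xi\cdot\nu=0$ and $\xi\cdot d\nu=0$. Integrating along segments gives
\begin{equation}\label{contact}
|\xi(\theta)\cdot\nu(\theta')|\lesssim|\theta-\theta'|^2 .
\end{equation}
Assume that $\xi$ is uniformly bi-Lipschitz in the first $r_1$ variables when the others are fixed, and that $\nu$ is so in the first $r_2$ variables. Let $\mathbb P=\mu\times\lambda$, where $\mu=\mu_N$ is supported in a fixed ball of $\R^{n+1}$ and $\lambda$ in $[0,1)^m$. We denote the coordinates by $(z,\theta)$.

Since $\mathbb P$ is a product, Lemma \ref{unif} gives $\Ent([z]_w,[\theta]_x)=\Ent([z]_w)+\Ent([\theta]_x)$. We refer to this as \emph{independence}. It persists under conditioning on a function of $\theta$, and then on a function of $z$ and of that first function. Define $\kappa\in[0,m]$ by
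\[
\Ent([\theta]_x)=mx-\int_0^x\kappa .
\]

Let $\bu=(u_0,u_1,u_2)$ with $u_0-u_1,\,u_1-u_2\in[0,x]$. Let $\theta_x$ be the lower corner of the cube of $[\theta]_x$, and put
\[
\cQ(x,\bu)=\big([\theta]_x,\ [\xi(\theta_x)\cdot z]_{u_0},\ [\pi_{\nu(\theta_x)}z]_{u_1},\ [z]_{u_2}\big).
\]
By \eqref{contact}, for $x'\ge x$ the partitions $\cQ(x',\bu)$ and $(\cQ(x,\bu),[\theta]_{x'})$ are equivalent. By independence,
\[
H(\bu)=\Ent(\cQ(x,\bu)\mid[\theta]_x)
\]
therefore does not depend on $x$. It extends continuously to $\{u_0\ge u_1\ge u_2\}$. It is non-decreasing, with Lipschitz constants $1,m,1$ in the three variables, and depends only on their positive parts. It is also \emph{submodular}: an increment in one variable does not increase when the other variables increase.

\begin{prop}\label{local}
For almost every $(x,u)\in(0,\infty)\times\R$, the function $H$ is differentiable at $(u,u-x,u-2x)$. Let $d_0,d_1,d_2$ be its partial derivatives there, and let $G(x,u)=H(u,u-x,u-2x)$. After a change on a null set, \textup{(S1)} and \textup{(S2)} hold. Moreover, almost everywhere,
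\begin{align}
d_0<1&\implies m-d_1\ge r_1-\kappa+\min\{\{\kappa\},1-d_0\},\label{locA}\\
d_2>0&\implies d_1\ge r_2-\kappa+\min\{\{\kappa\},d_2\}.\label{locB}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1: differentiability.} For almost every $u$, the derivative $\partial_0H(u,b,c)$ exists for all rational $c<b<u$, and it is non-increasing in $b$ and $c$. Hence, for all but countably many $x$, it has a limit $d_0(x,u)$ as $(b,c)\to(u-x,u-2x)$. This limit is non-decreasing in $x$. By submodularity, increments in the first variable near $(u,u-x,u-2x)$ lie between the corresponding increments at nearby rational $(b,c)$. So within distance $O(\eta)$ of this point, an increment of length $w$ equals $d_0w+o(\eta)$.

The same argument applies to the last variable at $(v+2x,v+x,v)$, and gives $d_2$ with its monotonicity. Since $G$ is differentiable almost everywhere, we obtain the differentiability of $H$, and (S1).

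\emph{Step 2: local coordinates.} Fix such a point, where $x$ is also a Lebesgue point of $\kappa$, and write $\bu=(u,u-x,u-2x)$. Let $\eta>0$ be small and rational. \emph{All entropy relations in the rest of this proof hold up to $o(\eta)$ as $\eta\to0$, uniformly for $0\le w\le\eta$.} In particular, we may move $x$ and $u$ by $o(\eta)$ to make them rational. Every entropy below is conditioned on $\cQ(x,\bu)$, which we omit from the notation.

In an atom of $\cQ(x,\bu)$, fix a point $z_*$, put $\xi_*=\xi(\theta_x)$ and $\nu_*=\nu(\theta_x)$, and write
\[
z-z_*=\delta^{u}X\xi_*+\delta^{u-x}Y+\delta^{u-2x}T\nu_*,\qquad Y\in\{\xi_*,\nu_*\}^\perp\cong\R^m .
\]
Let $\Xi$ and $\Psi$ be the components of $\delta^{-x}\xi(\theta)$ and $\delta^{-x}\nu(\theta)$ in $\{\xi_*,\nu_*\}^\perp$. All these variables are bounded. By \eqref{contact}, for a bounded function $b(\theta)$,
\begin{align*}
\delta^{-u}\,\xi(\theta)\cdot(z-z_*)&=X+\Xi\cdot Y+b(\theta)T+O(\delta^x),\\
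\delta^{x-u}\,\pi_{\nu(\theta)}(z-z_*)&=Y-T\Psi+O(\delta^x).
\end{align*}
Apply the differentiability of $H$ to $\cQ(x,\bu+(w_0,w_1,w_2))$ with $w_0\le w_1\le w_2$. This gives
\begin{equation}\label{e1}
\Ent([T]_w)=d_2w,\quad\Ent([Y]_w\mid[T]_\eta)=d_1w,\quad\Ent([X]_w\mid[Y,T]_\eta)=d_0w .
\end{equation}
The partitions $\cQ(x+\eta,\cdot)$ give in the same way
\begin{equation}\label{e2}
\Ent([X+\Xi\cdot Y]_\eta\mid[T]_\eta,[\theta]_{x+\eta})=d_0\eta,\quad
\Ent([Y-T\Psi]_\eta\mid[\theta]_{x+\eta})=d_1\eta .
\end{equation}
By the bi-Lipschitz assumptions, $\Ent([\Xi]_w)\ge(r_1-\kappa)w$ and $\Ent([\Psi]_w)\ge(r_2-\kappa)w$. Choose a basis by Lemma \ref{slice} for $\Xi$, for $\Psi$, and for $Y$ conditioned on $[T]_\eta$.

\emph{Step 3: proof of \eqref{locA}.} We may assume that $r_1-\kappa=q+s$, with an integer $q\ge0$ and $s\in(0,1]$. Then $\{\kappa\}=1-s$. Put $\beta=\cl{d_1-(m-q-1)}$. If $\beta=0$, there is nothing to prove. Otherwise let
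\[
\cF=([T]_\eta,[\Xi_{\le q}]_\eta,[Y_{>q+1}]_\eta),\qquad X'=X+\Xi_{\le q}\cdot Y_{\le q}.
\]
By independence, Lemma \ref{slice} and \eqref{e1},
\[
\Ent([X',Y_{q+1}]_w\mid\cF)\ge(d_0+\beta)w,\qquad\Ent([\Xi_{q+1}]_w\mid\cF)\ge sw,
\]
and $\Xi_{q+1}$ is independent of $(X',Y_{q+1})$ given $\cF$. Also,
\[
\Ent([X'+\Xi_{q+1}Y_{q+1}]_\eta\mid[\Xi_{q+1}]_\eta,\cF)\le d_0\eta .
\]
Indeed, by independence we may add $[\theta]_{x+\eta}$ to the conditioning, and then \eqref{e2} applies. Theorem \ref{RW} and $\eta\to0$ give $d_0\ge\min\{d_0+\beta,\frac12(s+d_0+\beta),1\}$. If $d_0<1$, this forces $d_0\ge\beta+s$. Thus $m-d_1\ge q+s+1-d_0$, as required.

\emph{Step 4: proof of \eqref{locB}.} Now write $r_2-\kappa=q+s$ in the same way. Put $\beta=(d_1-q)_+$; we may assume $\beta<1$. Let $U=Y-T\Psi$ and $\cF=([\Psi_{\le q}]_\eta,[U_{\le q}]_\eta)$. By Lemma \ref{slice} and \eqref{e2},
\[
\min\{d_1,q\}\eta\le\Ent([U_{\le q}]_\eta\mid[T]_\eta,[\theta]_{x+\eta})\le\Ent([U_{\le q}]_\eta\mid[\theta]_{x+\eta})\le\min\{d_1,q\}\eta .
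\]
Consequently $T$ is independent of $\cF$, and $\Ent([U_{q+1}]_\eta\mid[\Psi_{q+1}]_\eta,\cF)\le\beta\eta$. Moreover,
\[
\Ent([Y_{q+1},T]_w\mid\cF)\ge\Ent([T]_w)+\Ent([Y_{q+1}]_w\mid[Y_{\le q},T]_\eta)\ge(d_2+\beta)w .
\]
Given $\cF$, the variable $\Psi_{q+1}$ is independent of $(Y_{q+1},T)$, and $\Ent([\Psi_{q+1}]_w\mid\cF)\ge sw$. Theorem \ref{RW} gives $\beta\ge\min\{d_2+\beta,\frac12(s+d_2+\beta),1\}$. If $d_2>0$, then $\beta\ge s+d_2$, which proves \eqref{locB}.
\end{proof}

\section{The flux through a hole}\label{s:flux}

This section proves Theorem \ref{flux}. Put
\begin{gather*}
h=1-d_0,\qquad p=d_2,\qquad D=d_1-r/2,\qquad\omega=r/2-\kappa,\\
V(x,u)=G(x,u)-(1+r/2)u+K(x).
\end{gather*}
We must show that $V(x,u)\ge V(0,u)$ for $u\in\cK$. By (S1), $\partial_uV=p-h+D$, and
\begin{equation}\label{dV}
\begin{aligned}
\partial_xV&=-(D+\omega)-2p,\\
(\partial_x+\partial_u)V&=-h-p-\omega,\\
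(\partial_x+2\partial_u)V&=(D-\omega)-2h .
\end{aligned}
\end{equation}
Condition (S3) becomes
\begin{equation}\label{S3}
h>0\implies-D\ge\omega+\min\{\{\kappa\},h\},\qquad p>0\implies D\ge\omega+\min\{\{\kappa\},p\}.
\end{equation}
These relations and (S2) are preserved by the reflection $(x,u)\mapsto(x,2x-u)$, if we exchange $h$ with $p$ and replace $D$ by $-D$. We call this \emph{the symmetry}.

Let $\gamma=1$ for even $r$, and $\gamma=\frac12$ for odd $r$. If $h,p>0$, then $\omega\le0$ by \eqref{S3}. For odd $r$ we have, more precisely,
\begin{equation}\label{odd}
h,p>0\implies h,p\le2\omega_- .
\end{equation}
This is trivial if $\omega\le-\frac12$. If $-\frac12<\omega\le0$, then $\{\kappa\}=\frac12-\omega>-2\omega$, and we add the two inequalities in \eqref{S3}.

\medskip\noindent\emph{Step 1: choice of the initial time.}
Fix $0<\ez<\min\{r/2-\kappa_0,1\}$. The function $x_0\mapsto\min_{x\ge x_0}\int_0^x(\omega-\ez)$ is Lipschitz, vanishes at $0$, and is positive afterwards. It is locally constant off the set of $x_0$ for which $\int_{x_0}^x\omega\ge\ez(x-x_0)$ for all $x\ge x_0$. So this set has positive measure in every neighbourhood of $0$. Choose in it a Lebesgue point $x_0$ of $\omega$ at which the relations above hold for almost every $u$. It suffices to prove $V(x,u)\ge V(x_0,u)$ for $x\ge x_0$ and $u\in\cK$, and then let $x_0\to0$.

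Translate $x_0$ to $0$, and let $V_0,h_0,p_0$ denote the initial values. Now
\begin{equation}\label{start}
\int_0^x\omega\ge\ez x,\qquad|\{\omega\le0\}\cap[0,x]|=o(x)\quad\text{as }x\to0 .
\end{equation}
At time $0$ we have $\omega>0$, so $h_0p_0=0$ and $\omega+\{\kappa\}=r/2-\lfloor\kappa\rfloor\ge\gamma$. Thus \eqref{S3} gives, almost everywhere,
\begin{equation}\label{init}
V_0'\ge(1+\gamma)p_0\ \text{ on }\{p_0>0\},\qquad V_0'\le-(1+\gamma)h_0\ \text{ on }\{h_0>0\}.
\end{equation}

\medskip\noindent\emph{Step 2: crossings.}
Let $\cH$ and $\cP$ be the supports of $h\,dx\,du$ and $p\,dx\,du$. By (S2), $\cH$ is closed under moving backward in time with velocity $0$, and $\cP$ with velocity $2$. A \emph{crossing} is a point of $\cH\cap\cP$. Define the closed sets
\[
\cP_u=\{w:(\tfrac{u-w}2,u)\in\cP\},\qquad\cH_v=\{w:(\tfrac{w-v}2,w)\in\cH\}.
\]
For a point $c=(x,u)$, with $v=u-2x$, put
\begin{gather*}
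e(c)=V_0(u)-V(c),\qquad f(c)=V_0(v)-V(c),\\
\mathsf p_c(y)=\int_{[v,v+y]\cap\cP_u}p_0,\qquad\mathsf q_c(y)=\int_{[u-y,u]\cap\cH_v}h_0 .
\end{gather*}
The symmetry exchanges $e$ with $f$, and $\mathsf p$ with $\mathsf q$. For $0\le y\le2x$ we claim that
\begin{align}
c\in\cH&\implies V(x-y/2,u)\le V(c)+\mathsf p_c(y),\label{vert}\\
c\in\cP&\implies V(x-y/2,u-y)\le V(c)+\mathsf q_c(y),\label{slant}\\
c\in\cH&\implies V(x/2,u)\le V_0(u-x)-\ez x .\label{future}
\end{align}

Indeed, a point $c\in\cH$ is a limit of points $(x',u')$ with $h(x',u')>0$, such that the relations above hold almost everywhere on the lines of velocities $0$ and $1$ through $(x',u')$. On $[0,x']\times\{u'\}$ we have $\partial_xV\ge-2p$, and $p(t,u')\le p_0(u'-2t)\mathbf 1_{\cP}(t,u')$ for almost every $t$. Integrate, substitute $w=u'-2t$, and pass to the limit using that $\cP$ is closed. This gives \eqref{vert}, and \eqref{slant} is symmetric.

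Next, by (S2),
\[
V(x'/2,u')-V(x',u')\le\int_{x'/2}^{x'}2p(t,u')\,dt\le\int_0^{x'}p(t,u'-x'+t)\,dt .
\]
By the second line of \eqref{dV}, the last integral is at most $V_0(u'-x')-V(x',u')-\int_0^{x'}\omega$. This gives \eqref{future}.

On the same vertical lines, $p=0$ whenever $\omega>0$. So $e(c)\le2|\{\omega\le0\}\cap[0,x]|$ on $\cH$, and the same bound holds for $f$ on $\cP$. Define
\[
\Lambda=\min\{e+\gamma f,\ f+\gamma e\}.
\]
By \eqref{start}, there is $x_*>0$ such that
\begin{equation}\label{boot}
\Lambda(x,u)\le\ez x\quad\text{at all crossings with }x\le x_* .
\end{equation}
In Steps 3--5 we deduce from \eqref{boot} that $\Lambda\le0$ at all crossings with $x\le2x_*$.

\medskip\noindent\emph{Step 3: inequalities for the initial data.}
Let $(x,u)\in\cH$ with $x\le2x_*$. Let $t\le x/2$ be the largest time with $(t,u)\in\cP$, or $t=0$ if there is none. Then $V(t,u)\le V(x/2,u)$ by \eqref{vert}. If $t>0$, then $(t,u)$ is a crossing, and \eqref{future} at $(2t,u)$ gives $f(t,u)\ge2\ez t$. Since $\gamma\ge\frac12$, \eqref{boot} forces $e(t,u)\le0$. This also holds if $t=0$. Therefore
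\begin{equation}\label{half}
V_0(u)\le V(x/2,u)\le V_0(u-x)-\ez x,\qquad(x,u)\in\cH,\ x\le2x_* .
\end{equation}
By the symmetry, $V_0(w+t)\ge V_0(w)+\ez t$ whenever $(t,w+2t)\in\cP$ and $t\le2x_*$.

We deduce that, for $c=(x,u)$, $v=u-2x$ and $0\le y\le x\le2x_*$,
\begin{equation}\label{feet}
\begin{aligned}
c\in\cP&\implies V_0(v+y)\ge V_0(v)+(1+\gamma)\mathsf p_c(y),\\
c\in\cH&\implies V_0(u-y)\ge V_0(u)+(1+\gamma)\mathsf q_c(y).
\end{aligned}
\end{equation}
To see the first, let $w\in\cP_u\cap[v,v+y]$; this set contains $v$. Since $v+y-w\le(u-w)/2$, we have $V_0\ge V_0(w)$ on $[w,v+y]$. Hence $V_0$ has non-negative increment over each component of $[v,v+y]\setminus\cP_u$, and $V_0'\ge0$ almost everywhere on $\cP_u\cap[v,v+y]$. Now use \eqref{init}. The second inequality is symmetric.

\medskip\noindent\emph{Step 4: an earliest bad crossing.}
Let $c=(x,u)$ be a crossing with $x\le2x_*$, and let $0<y\le x$. We have two moves to earlier crossings. Write $\Delta$ for the resulting change of a quantity. By \eqref{vert}, \eqref{slant} and \eqref{feet}:
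\begin{enumerate}
\item[(M0)] If $v+y\in\cP_u$, the move to $(x-y/2,u)$ has $\Delta e\ge-\mathsf p_c(y)$ and $\Delta f\ge\gamma\mathsf p_c(y)$.
\item[(M2)] If $u-y\in\cH_v$, the move to $(x-y/2,u-y)$ has $\Delta f\ge-\mathsf q_c(y)$ and $\Delta e\ge\gamma\mathsf q_c(y)$.
\end{enumerate}

Suppose that $\Lambda=2\alpha>0$ at some crossing $(x_1,u_1)$ with $x_1\le2x_*$. Approximate $\omega$ in $L^2[0,2x_*]$ by a step function $\bar\omega$. Let $M$ be the uncentered maximal function of $|\omega-\bar\omega|\mathbf 1_{[0,2x_*]}$. For a sufficiently good approximation,
\[
J(x):=\frac{15}{\ez}\int_0^xM\le\alpha,\qquad x\le2x_* .
\]
Consider the crossings in the compact triangle $u\le u_1$, $u-2x\ge u_1-2x_1$ that satisfy $\Lambda\ge\alpha+J(x)$. Choose one, $c=(x,u)$, with $x$ minimal. Then $x>0$. All our moves stay in this triangle.

If $e(c)>0$, then $\cP_u$ accumulates at $v$ from the right. Indeed, \eqref{half} and \eqref{vert} give $e(c)\le\mathsf p_c(x)$, so $\cP_u$ meets $(v,v+x]$. If it had a first point $v+y$ there, then $\mathsf p_c(y)=0$, and (M0) would contradict minimality. Likewise, if $f(c)>0$, then $\cH_v$ accumulates at $u$ from the left.

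By the symmetry we may assume $e(c)\ge f(c)$. Then $e(c)>0$ and $\Lambda(c)=f(c)+\gamma e(c)$. Arbitrarily short moves (M0) are available, and they do not decrease $f+\gamma e$. This contradicts minimality if $\gamma=1$. It also does so if $e(c)>f(c)$, because this strict inequality survives a short move.

\medskip\noindent\emph{Step 5: the case $\gamma=\frac12$ and $e(c)=f(c)>0$.}
Both $\cP_u$ and $\cH_v$ now accumulate as above. We work in a left neighbourhood of $x$ on which $\bar\omega$ is constant.

Suppose first that this constant is positive. Then $\omega_-\le|\omega-\bar\omega|$. Using \eqref{odd} in the proof of \eqref{slant}, we see that a short move (M2) increases $V$ by at most $4\int_{x-y/2}^x\omega_-$. It does not decrease $V_0$ at either endpoint. So $\Delta\Lambda\ge-6\int_{x-y/2}^xM\ge\Delta J$, a contradiction. Hence $\bar\omega\le0$.

By \eqref{half}, the move (M2) also has $\Delta e\ge\ez y-\mathsf q_c(y)$. It would not decrease $\Lambda$ if $\mathsf q_c(y)\le\ez y/3$. Therefore
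\begin{equation}\label{dense}
\mathsf q_c(y)>\ez y/3\qquad\text{whenever }0<y\le x\text{ and }u-y\in\cH_v .
\end{equation}
Choose a small $y_1>0$ with $v+y_1\in\cP_u$. Let $y_2,y_3\ge y_1$ be the least numbers with $u-y_2\in\cH_{v+y_1}$ and $u-y_3\in\cH_v$. Then $y_2\le y_3$. Since $\mathsf q_c(y_3)\le y_1$, \eqref{dense} gives $y_3\le3y_1/\ez$. The point
\[
c'=\big(x-\tfrac{y_1+y_2}2,\ u-y_2\big)
\]
is a crossing. We reach it from $c$ by going back with velocity $1$ to $c''=(x-y_1,u-y_1)\in\cP$, and then with velocity $2$. By \eqref{slant} and the choice of $y_2$, we have $V(c')\le V(c'')$.

Approximate the segment from $c''$ to $c$ by parallel segments on which our relations hold almost everywhere. Let $I_h$ and $I_p$ be the limits, along a subsequence, of the time integrals of $h$ and $p$ over them. By \eqref{dV},
\begin{equation}\label{loss}
V(c')-V(c)\le I_h+I_p+\int_{x-y_1}^x\omega .
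\end{equation}
Since $\cH$ and $\cP$ are closed, (S2) gives
\[
I_h\le\mathsf q_{(x-y_1/2,\,u)}(y_2),\qquad I_p\le\mathsf p_{(x-y_1/2,\,u-y_1)}(y_1).
\]
The two base points here belong to $\cH$ and to $\cP$, respectively. So \eqref{feet} yields
\begin{equation}\label{gain}
V_0(u-y_2)\ge V_0(u)+\tfrac32I_h,\qquad V_0(v+y_1)\ge V_0(v)+\tfrac32I_p .
\end{equation}

We bound $I_h$ and $I_p$ in a second way. Consider the point $(x-y,u-y)$ of the segment, where $0<y<y_1$. The line of velocity $2$ from $(0,v+y_1)$ passes through the position $u-y$ at the earlier time $x-(y+y_1)/2$, and lies in $\cP$ there. The line of velocity $2$ through $(x-y,u-y)$ passes through the position $u-y_3$ at the earlier time $x-(y+y_3)/2$, at a point of $\cH$. Approximate the line from $(0,v+y_1)$ and the vertical line at $u-y_3$ as in Step 2. Then \eqref{odd} and (S2) give
\[
I_h\le2\int_0^{y_1}\omega_-\big(x-\tfrac{y+y_1}2\big)\,dy,\qquad
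I_p\le2\int_0^{y_1}\omega_-\big(x-\tfrac{y+y_3}2\big)\,dy .
\]
Put $R=\int_{x-y_3}^x|\omega-\bar\omega|$, so that $R\le\frac3\ez\int_{x-y_1}^xM$. As $\bar\omega\le0$, both $I_h$ and $I_p$ are at most $-2\bar\omega y_1+4R$. Also $\int_{x-y_1}^x\omega\le\bar\omega y_1+R$. By \eqref{loss} and \eqref{gain}, the move from $c$ to $c'$ has
\[
\Delta\big(f+\tfrac12e\big)\ge-\frac32\Big(\frac{I_h}2+\int_{x-y_1}^x\omega\Big)\ge-\frac92R .
\]
The same bound holds for $\Delta(e+\frac12f)$, with $I_p$ in place of $I_h$. Hence $\Delta\Lambda\ge\Delta J$, which contradicts minimality.

\medskip
We have shown that \eqref{boot} for $x_*$ implies \eqref{boot} for $2x_*$. So \eqref{half} holds without restriction on $x$. If $u\in\cK$, then $(x,u)\in\cH$ for all $x$, and the first inequality in \eqref{half} is the assertion of Theorem \ref{flux}.\qed

\section{Bounds for the initial mass}\label{s:mass}

We prove Proposition \ref{mass}. Its hypothesis implies $L\in\cK$. Since $(\partial_x+\partial_u)G=d_0-d_2\le\varphi$,
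\begin{equation}\label{split}
G(0,L)-G(0,L-y)\le\int_{L-y}^L\varphi+\big(G(0,L)-G(y,L)\big).
\end{equation}
Theorem \ref{flux} now gives \eqref{masseq} with $B=\kappa_0$. For the second assertion, write $\kappa_0=j+1-s$, where $j=\lfloor\kappa_0\rfloor$ and $s\in(0,1]$. It is convenient to follow individual particles.

\begin{lemma}\label{paths}
There is a measure $\rho$ on the concave paths $\zeta:[0,\infty)\to\R$ with slopes in $\{0,1,2\}$ with the following property. For $i=0,1,2$, the image of $\mathbf 1_{\{\zeta'(x)=i\}}\,dx\,d\rho$ under $(x,\zeta)\mapsto(x,\zeta(x))$ is $d_i\,dx\,du$.
\end{lemma}

\begin{proof}
By (S2), $m_0=\partial_xd_0$ and $m_2=-(\partial_x+2\partial_u)d_2$ are non-negative measures. By (S1), $(\partial_x+\partial_u)d_1=m_2-m_0$. Mollify, using only later times, and add a small positive constant to $d_1$ and $d_2$. The resulting functions are the densities of the Markov process whose velocity drops from $2$ to $1$ at rate $m_2/d_2$, and from $1$ to $0$ at rate $m_0/d_1$. A path is described by its starting point and two switching times in $[0,\infty]$. Take a weak limit in these parameters.
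\end{proof}

By (S1), the starting points have density $\partial_uG(0,\cdot)$. The paths which start to the left of $u$ and reach $u$ by time $x$ have mass $G(0,u)-G(x,u)$. The final positions of the paths that stop have density $\varphi$.

Since $\kappa_0<c_r$, one of the following two cases applies.

\medskip\noindent\emph{Case 1: $\kappa_0<1$.}
Here $j=0$. By (S3), $d_0\ge1-\kappa$ almost everywhere on $\{d_1+d_2>0\}$. So almost every path satisfies $\varphi(\zeta(x))\ge1-\kappa(x)$ at almost all times at which it moves. Since $\zeta'$ is non-increasing and $x-K(x)\ge sx$, we also have
\begin{equation}\label{abel}
\int_0^x\zeta'(1-\kappa)\ge s\,(\zeta(x)-\zeta(0)).
\end{equation}

Let $\psi$ be the density, on $[L-y,L]$, of the starting points of the paths that reach $L$. Put $g(u)=\int_L^u(\varphi-s)$ and $g_*(u)=\min_{[u,L]}g$. We shall prove that
\begin{equation}\label{origin}
\int_{L-y}^L\psi\le g_*(L)-g_*(L-y).
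\end{equation}
The right side is at most $(\varphi_*-s)_+y$. The other paths starting in $[L-y,L]$ stop in this interval. So \eqref{origin} gives \eqref{masseq}.

By \eqref{abel}, $\psi$ vanishes almost everywhere off $\{g=g_*\}$. On this set, $g_*'=\varphi-s$ almost everywhere.

There are arbitrarily small typical times with $\kappa\le\kappa_0$. At these times, (S3) gives $d_2=0$ and $d_1\le(\varphi-s)_+$ on $\{\varphi<1\}$. Letting the time tend to $0$, we get $\psi\le(\varphi-s)_+$ there. Hence $\psi\le g_*'$ almost everywhere on $\{\varphi<1\}$.

Next let $u\in\cK$ and $L-y\le v<u\le L$, with $\int_v^u\psi>0$. Among the paths from $[v,u)$ that reach $L$, choose a typical path $\zeta$ whose time $x$ of arrival at $u$ is close to the essential supremum. By Theorem \ref{flux}, $\int_v^u\psi\le K(x)+o(1)$. Let $x'$ be its time of arrival at $u'\in[u,L]$. By \eqref{abel} and $\zeta'\ge1$,
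\[
\int_u^{u'}\varphi\ge\int_x^{x'}\zeta'(1-\kappa)\ge s(u'-\zeta(0))-(u-\zeta(0))+K(x).
\]
Optimizing in $u'$ gives
\begin{equation}\label{block}
\int_v^u\psi\le(1-s)(u-v)-\big(g(u)-g_*(u)\big).
\end{equation}
In particular, $\psi\le1-s$ almost everywhere on $\cK$. So $\psi\le g_*'$ almost everywhere on $\cK\cap\{\varphi=1\}$ as well.

Finally, let $(v,u)$ be a component of $(L-y,L)\setminus\cK$. Then $(1-s)(u-v)=g(u)-g(v)$. By \eqref{block}, $\int_v^u\psi\le g_*(u)-g_*(v)$; this is trivial if the integral vanishes. Summing proves \eqref{origin}.

\medskip\noindent\emph{Case 2: $\kappa_0<r^2/(2r+4)$.}
We first show that there is no crossing $c=(x,u)$ with $x>0$ and $u\in\cK$. Here we use Step 2 of Section \ref{s:flux} without translating time. The proof of \eqref{future} gives $f(c)\ge\int_0^{2x}\omega\ge(r-2\kappa_0)x$. On the other hand, $f(c)\le2|\{\kappa\ge r/2\}\cap[0,x]|\le4\kappa_0x/r$. These two bounds are incompatible in the present case.

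Consequently, paths pass through the points of $\{\varphi<1\}$ only with velocity $1$, apart from null sets. Such points accumulate at $L$ from the left. Let $\beta(\ell)=-\partial_xG(\ell,L)$ be the density of the times of arrival at $L$, and write $\phi(w)=\varphi(L-w)$. For almost all $x,w>0$ with $\phi(w)<1$,
\begin{equation}\label{arrive}
\beta(x+w)\le d_1(x,L-w)\le\max\{\lfloor\kappa(x)\rfloor,\ \kappa(x)-1+\phi(w)\}.
\end{equation}
Put $\beta_1=\cl{\beta-j}$ and $s_1=\cl{j+1-\kappa}$. Then for almost all $x,w>0$,
\begin{equation}\label{sumset}
s_1(x)>0\implies\beta_1(x+w)\le\phi(w),\qquad\beta_1(x+w)>0\implies s_1(x)\le\phi(w).
\end{equation}
Let $w\to0$ in \eqref{arrive} through values with $\phi(w)\le\varphi_*$. We obtain, almost everywhere,
\begin{equation}\label{atzero}
\beta\le\kappa,\qquad\text{and}\qquad\beta_1\le(\varphi_*-s_1)_+\ \text{ on }\{s_1>0\}.
\end{equation}

Let $b(x)=\int_0^x(\varphi_*-s_1)$ and $b^*(x)=\max_{[0,x]}b$. Let $S$ be the support of $s_1\,dx$; it contains $0$. Below, $\ell$ denotes a typical time with $\beta_1(\ell)>0$. By the second implication in \eqref{sumset}, $b(\ell)=b^*(\ell)$. By the first implication and continuity,
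\begin{equation}\label{onS}
\int_t^{t+w}\beta_1\le\int_0^w\phi\le\varphi_*w,\qquad t\in S,\ w>0 .
\end{equation}
Together with \eqref{atzero}, these facts give $\beta_1\le(b^*)'$ almost everywhere on $S$.

Suppose now that $\ell$ lies in a complementary interval of $S$ with left endpoint $t$. For every $x\le t$, \eqref{onS} and \eqref{sumset} give
\[
\int_t^\ell\beta_1+\int_x^ts_1\le\int_0^{\ell-x}\phi\le\varphi_*(\ell-x).
\]
Optimizing in $x$, we get $\int_t^\ell\beta_1\le b^*(\ell)-b^*(t)$. Summing over $S$ and its complementary intervals yields $\int_0^\ell\beta_1\le b^*(\ell)=b(\ell)$.

The function $t\mapsto t-\cl{t-j}$ is non-decreasing, so $\beta-\beta_1\le\kappa-1+s_1$ by \eqref{atzero}. Hence
\[
\int_0^\ell\beta\le K(\ell)-\ell+\varphi_*\ell\le(j+\varphi_*-s)\ell .
\]
Between the essential supremum of such $\ell\le y$ (or $0$ if there is none) and $y$, we have $\beta\le j$. Therefore $G(0,L)-G(y,L)\le(j+(\varphi_*-s)_+)y$, and \eqref{split} completes the proof.\qed

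\section{Proofs of Theorems \ref{main} and \ref{lines}}\label{s:proof}

We begin with reductions common to both theorems. By countable stability, it suffices to bound the set where the projection has dimension less than $\sigma'$, for each $\sigma'<\sigma$. We may therefore lower $\sigma$ slightly. Choose $a<\Hd Z$, as close to $\Hd Z$ as we wish, so that $\sigma'<\sigma<a$. In Theorem \ref{lines} we also arrange that $\sigma<1$ and $j+\sigma<a$. Replace $Z$ by a compact subset carrying an $a$-Frostman probability measure $\mu$. The exceptional set only grows, and it is now Borel.

Work in a small chart $[0,1]^m$ of $\Sigma$. For Theorem \ref{main}, let $\nu$ be the parametrization and $\xi$ the unit normal of $\Sigma$ in $S^n$. For Theorem \ref{lines}, exchange their roles. The derivative of the normal has rank at least $r$. So in suitable coordinates the assumptions of Section \ref{s:system} hold, with $(r_1,r_2)=(r,m)$ for hyperplanes and $(r_1,r_2)=(m,r)$ for lines.

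Suppose that one of the four estimates fails. Then a compact set of exceptional parameters carries a $\tau$-Frostman probability measure $\lambda$, where $\tau\le m$ exceeds the right side of that estimate with $a$ in place of $\Hd Z$. Put $\kappa_0=m-\tau$. Then $\kappa_0<r/2$, and $\kappa_0<c_r$ in the cases \eqref{main2} and \eqref{lines2}.

For each $\theta\in\operatorname{spt}\lambda$, cover the projection of $Z$ by finitely many open balls with arbitrarily small dyadic radii $\varrho_i$ and $\sum\varrho_i^{\sigma'}\le1$. By compactness, finitely many such covers serve for all $\theta$. Pigeonholing the radii gives arbitrarily small $\delta=2^{-N}$ and events $\Omega$ with $(\mu\times\lambda)(\Omega)\ge N^{-2}$. For each $\theta$, the section $\Omega^\theta$ has a projection covered by $\lesssim\delta^{-\sigma'}$ balls of radius $\delta$.

Spread $\mu$ uniformly over each dyadic $\delta$-cube, and enlarge the sections to unions of such cubes. Now apply Section \ref{s:system}, and put $A(u)=G(0,u)$. We have
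\begin{equation}\label{data}
K(x)\le\kappa_0x,\qquad A(u)\ge au\ \ (0\le u\le1),\qquad A'(u)=n+1\ \ (u>1).
\end{equation}
Some section of $\Omega$ has mass $\delta^{o(1)}$. By Lemma \ref{unif}, it follows that $H(1,1,0)\le\sigma'$ for hyperplanes, and $H(1,0,0)\le\sigma'$ for lines.

\begin{proof}[Proof of Theorem \ref{main}]
Let $p_\infty(v)=\lim_{x\to\infty}d_2(x,v+2x)$, $P(v)=\int_0^vp_\infty$ and $F=A-P$. By \eqref{data}, the partial derivatives of $H$ take their maximal values $1,m,1$ where all coordinates exceed $1$. So $p_\infty=1$ on $(1,\infty)$, and $H(U,U,1)=A(1)+n(U-1)$ for $U\ge1$. Also $H(U,U,0)\le H(1,1,0)+n(U-1)$. With $U=1+2x$, submodularity gives
\[
\int_0^1d_2(x,v+2x)\,dv\ge H(U,U,1)-H(U,U,0)\ge A(1)-\sigma'
\]
for almost every $x$. Hence $F(1)\le\sigma'<\sigma$, and $1\ge P(1)>a-\sigma$.

Let $v$ minimize $P(u)-(a-\sigma)u$ on $[0,1]$. Then $v<1$ and $F(v)\ge\sigma v$. Moreover, $P(v+y)-P(v)\ge(a-\sigma)y$ for all $y>0$.

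Define a reflected system by
\begin{gather*}
(\tilde d_0,\tilde d_1,\tilde d_2)(x,u)=(1-d_2,\ m-d_1,\ 1-d_0)(x,2x-u),\\
\tilde G(x,u)=G(x,2x-u)+(m+2)(u-x).
\end{gather*}
By Proposition \ref{local} with $(r_1,r_2)=(r,m)$, this is an $(r,\kappa)$-system, and $\tilde\varphi(u)=1-p_\infty(-u)$. Apply Proposition \ref{mass} with $L=-v$, $y=1-v$ and $\varphi_*=1-(a-\sigma)$. After rearranging,
\[
F(1)-F(v)\ge(m+1-B)(1-v).
\]

For \eqref{main1}, take $B=\kappa_0$. Then $m+1-B=1+\tau>\sigma$. For \eqref{main2}, take the second value of $B$. Then
\[
m+1-B=\min\{\lceil\tau\rceil+1,\ 1+\tau+a-\sigma\}\ge\sigma,
\]
because $\tau>\lceil\sigma\rceil-2$ and $\tau>2\sigma-a-1$. In both cases $F(1)\ge\sigma$, a contradiction.

The almost everywhere statement follows from \eqref{main1} by letting $\sigma$ increase to $\min\{\Hd Z,n\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lines}]
By Proposition \ref{local} with $(r_1,r_2)=(m,r)$, the functions $G,d_0,d_1,d_2$ form an $(r,\kappa)$-system. We have $\varphi=0$ on $(-\infty,0)$. By submodularity, $\int_0^1\varphi\le H(1,0,0)<\sigma$.

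Let $L$ minimize $\int_0^u(\varphi-\sigma)$ on $[0,1]$. Then $L>0$, and Proposition \ref{mass} applies with $\varphi_*=\sigma$. Taking $y=L$ gives $a\le\sigma+B$.

For \eqref{lines1}, we have $B=\kappa_0<a-\sigma$. For \eqref{lines2}, we have $\kappa_0<j+1-(2\sigma+j-a)_+$. The second value of $B$ is then at most $j+(\sigma+\kappa_0-j-1)_+<a-\sigma$. Both cases are contradictory.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CCLLMS} P. Cholak, M. Cs\"ornyei, N. Lutz, P. Lutz, E. Mayordomo and D. M. Stull, \emph{Bounding the dimension of exceptional sets for orthogonal projections}, arXiv:2411.04959.
\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, Invent. Math. 240 (2025).
\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.
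\bibitem{FO} K. F\"assler and T. Orponen, \emph{On restricted families of projections in $\R^3$}, Proc. Lond. Math. Soc. 109 (2014).
\bibitem{GGGHMW} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague and H. Wang, \emph{On restricted projections to planes in $\R^3$}, Amer. J. Math. 148 (2026), 915--960.
\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, arXiv:2211.09508.
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem{KOV} A. K\"aenm\"aki, T. Orponen and L. Venieri, \emph{A Marstrand-type restricted projection theorem in $\R^3$}, arXiv:1708.04859.
\bibitem{Ka} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968).
\bibitem{KM} R. Kaufman and P. Mattila, \emph{Hausdorff dimension and exceptional sets of linear transformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975).
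\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. 7 (1994).
\bibitem{Liu} J. Liu, \emph{Restricted projections to lines in $\R^{n+1}$}, arXiv:2312.04453.
\bibitem{Liu2} J. Liu, \emph{Restricted projections to hyperplanes in $\R^n$}, arXiv:2604.14662.
\bibitem{Mac} A. M. Macbeath, \emph{On measure of sum-sets. III. The continuous $\alpha+\beta$ theorem}, Proc. Edinburgh Math. Soc. 12 (1961).
\bibitem{Mann} H. B. Mann, \emph{A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. 43 (1942).
\bibitem{Mar} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. 4 (1954).
\bibitem{Mat} P. Mattila, \emph{Hausdorff dimension, orthogonal projections and intersections with planes}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975).
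\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.
\bibitem{PYZ} M. Pramanik, T. Yang and J. Zahl, \emph{A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\R^3$}, arXiv:2207.02259.
\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.
\bibitem{Xie} X. Xie, \emph{Falconer estimate for circular and cinematic Furstenberg problem}, arXiv:2610.35213.
\end{thebibliography}

\end{document}
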